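\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\1{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\title{\bf The Wiener sausage law for arbitrary continuous planar semimartingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we determine the size of the range of a general continuous semimartingale $X$ in the plane. We prove that the area of the $\e$-neighbourhood of the path, multiplied by $\log(1/\e)$, converges in probability to $\pi\int\sqrt{\det d\la X\ra}$. No Markov property, ellipticity or regularity of the volatility is assumed. We also prove a non-asymptotic bound for every square integrable planar martingale, with or without jumps. In particular, a $\Z^2$-valued martingale of total variance $v\ge2$ visits on average at most $Cv/\log v$ sites, which is the order attained by the simple random walk.
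\end{abstract}

\section{Introduction}

By a classical theorem of Dvoretzky and Erd\H os \cite{DE}, the simple random walk on $\Z^2$ visits about $\pi n/\log n$ sites in $n$ steps. The continuous counterpart concerns the Wiener sausage $S_\e$, the set of points within distance $\e$ of a planar Brownian path of duration $T$. Its area is equivalent to $\pi T/\log(1/\e)$, see Spitzer \cite{Sp} and Le Gall \cite{LG}. Such asymptotics were extended to Riemannian manifolds by Chavel and Feldman \cite{CF}, and to elliptic diffusions by Sznitman \cite{Sz}. These works rely on the Markov property and on the probability of hitting a given small disc.

Much less is known when the volatility depends on the past of the path. In \cite{BKS}, Benjamini, Kozma and Schapira introduced the balanced excited random walks. These are martingales whose step distribution depends on whether the current site is new. For the planar walk which moves along one axis from new sites and along the other from old ones, Angel, Holmes and Ram\'\i rez \cite{AHR} proved that the range is $o(n)$, with an iterated logarithmic gain. Recently Qin \cite{Q} obtained the asymptotics $\pi n/\log n$ for the related walk $M(2,1,2)$. To our knowledge, it has remained open whether the martingale property alone forces the logarithmic correction, and whether the sausage law survives for a general adapted volatility.

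We answer both questions in the affirmative. For every continuous planar semimartingale,
\begin{equation}\label{main1}
\log(1/\e)\,|S_\e|\longrightarrow \pi\int_0^T\sqrt{\det d\la X\ra_t}\qquad\text{in probability, as }\e\to0 .
\end{equation}
For every planar martingale with $v=\E|X_T-X_0|^2<\infty$, and with an absolute constant $C$,
\begin{equation}\label{main2}
\E|S_\e|\le C\Big(\e^2+\frac{v}{\log(2+v/\e^2)}\Big)\qquad\text{for all }\e>0 .
\end{equation}

The main obstacle is that the Brownian estimates for hitting a given disc are false in this generality. For any $\delta>0$, the modulus of the diffusion with covariance $I+\delta\, x\otimes x/|x|^2$ is a multiple of a Bessel process of dimension less than $2$, so this diffusion hits the origin. The example goes back to Gilbarg and Serrin \cite{GS}. One must show that a martingale cannot aim at many points at once.

To do so, we study the density of the occupation measure as a function of the scale. Around a visited point, It\^o's formula forces this density to fluctuate at most scales. A deterministic weak type inequality limits the area on which such fluctuations can occur, and this gives \eqref{main2}. To obtain \eqref{main1}, we freeze the volatility on short time intervals. The resulting error is a singular integral of a small measure, and we can control it uniformly over all scales.

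The picture of the density as a branching diffusion indexed by the logarithm of the scale goes back, for Brownian motion, to Ray \cite{R}. Our use of an auxiliary space-time Brownian motion follows the probabilistic approach to harmonic analysis of \cite{BGS,BM}.

Section 2 contains the notations and the classical results that we use. In Section 3 we prove a pathwise estimate and deduce \eqref{main2}. Section 4 shows that the constant $\pi$ is stable under perturbations of the covariance which are small in mean. In Section 5 we prove \eqref{main1}. Two technical lemmas are proven in the appendices.

\section{Notations}

We write $|\cdot|$ for the Lebesgue measure of a set, the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. For symmetric matrices, $A:A':=\tr(AA')$. The open disc of centre $y$ and radius $r$ is $B(y,r)$, and $B_r:=B(0,r)$. We set
\[
G_s(x):=\frac1{2\pi s}e^{-|x|^2/2s},\qquad \chi^{(r)}(x):=r^{-2}\chi(x/r),\qquad \ell:=\log(1/\e).
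\]
For a finite signed measure $\nu$ on $\R^2$, $\|\nu\|$ is its total variation and $\cM\nu(y):=\sup_{r>0}r^{-2}|\nu|(B(y,r))$. The constant $C$ may change from line to line. It is absolute unless stated otherwise.

\subsection{Sausages and occupation measures}

Filtrations satisfy the usual conditions. For an $\R^2$-valued process $X$ on $[0,T]$ and $J\subset[0,T]$, define
\[
S_\e(J):=\bigcup_{t\in J}B(X_t,\e),\qquad S_\e:=S_\e([0,T]).
\]
A continuous semimartingale is written $X=X_0+M+V$, where $M$ is a local martingale and $V$ has total variation $\|V\|$ on $[0,T]$. With $\la M\ra$ the matrix of brackets, we define
\[
A(W):=\int_0^T\1_W(X_t)\,d\la M\ra_t,\qquad \mu:=\tr A,\qquad
\cD_t:=\int_0^t\sqrt{\det\big(d\la M\ra/dc\big)}\;dc .
\]
Here $c$ is any continuous increasing process with $d\la M\ra\ll dc$. By homogeneity, $\cD$ does not depend on this choice, and $\cD_T$ is the integral in \eqref{main1}. We say that $X$ has \emph{coefficients} $(a,b)$ if $d\la M\ra_t=a_t\,dt$ and $dV_t=b_t\,dt$.

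\subsection{Classical results}

\noindent\textbf{Weak type inequalities} (\cite[Chapters I and II]{St}, \cite{BCP}). Let $\Gamma$ be smooth on $\R^2\setminus\{0\}$, homogeneous of degree $-2$, with mean zero on circles. Let $\psi$ satisfy $\int\psi=0$ and $|\psi|+|\nabla\psi|=O((1+|x|)^{-4})$. Each of the functions
\begin{equation}\label{weak}
\cM\nu(y),\qquad \sup_{r>0}\Big|\int_{|y-x|>r}\Gamma(y-x)\,\nu(dx)\Big|,\qquad
\Big(\int_0^\infty|\psi^{(r)}*\nu(y)|^2\frac{dr}r\Big)^{1/2}
\end{equation}
exceeds $\lambda$ on a set of area at most $C\|\nu\|/\lambda$, where $C$ depends only on the kernel. The case of measures follows from the case of $L^1$ by mollification and Fatou's lemma.

\medskip
\noindent\textbf{Knight's theorem} (\cite[Chapter V, Section 1]{RY}). Let $L^1,\dots,L^n$ be continuous local martingales, null at $0$, with $\la L^j,L^k\ra=0$ for $j\ne k$. On an extension of the probability space, there are independent standard Brownian motions $\beta_k$ such that $L^k=\beta_k(\la L^k\ra)$.

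\medskip
\noindent\textbf{Krylov's estimate} (\cite[Chapter 2]{K}). If $X$ has coefficients bounded by $K$, then for all Borel sets $O\subset\R^2$,
\begin{equation}\label{krylov}
\E\int_0^T\sqrt{\det a_t}\;\1_O(X_t)\,dt\le C_{K,T}|O|^{1/2}.
\end{equation}

\section{Upper bound for the area}

\subsection{A pathwise estimate}

We start with a deterministic lemma, which is proven in Appendix A. We use the convention $0/0=0$.

\begin{lem}\label{fisher}
Let $\chi\in C_c^\infty(B_1)$ take values in the symmetric matrices, with $\int\chi=c_\chi I$. Let $A$ be a finite measure with values in the nonnegative symmetric matrices, and $\mu=\tr A$. For $r>0$, set $r_k:=2^{-k}r$, $m_k:=G_{4r_k^2}*\mu$ and $\chi^{(r)}*A(y):=\int\chi^{(r)}(y-x):A(dx)$. Then for all $\lambda>0$,
\[
\Big|\Big\{\sum_{k\ge1}\frac{(\chi^{(r_k)}*A-c_\chi m_k)^2}{m_k}>\lambda\Big\}\Big|\le C_\chi\frac{\|\mu\|}\lambda .
\]
\end{lem}

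We fix a smooth radial function $\varphi\ge0$, supported in $\{1/2<|x|<1\}$, with $\int\nabla\varphi\otimes\nabla\varphi=I$. Let $c_0:=\max\varphi$, and let $C_0$ satisfy $\frac12|D^2\varphi|\le C_0G_4$. Given $\delta\in(0,1)$, we say that $x\ge0$ is \emph{quiet} for a Brownian motion $\beta$ if
\[
\Big(x\ge\sqrt\delta\ \text{ and }\ |\beta(x^2)|\le\delta x\Big)\quad\text{or}\quad
\Big(x<\sqrt\delta\ \text{ and }\ \sup_{t\le\delta}|\beta(t)|\ge c_0/2\Big).
\]

\begin{lem}\label{quiet}
The following holds for all small $\delta$ and all $n\ge1$. Let $\beta_1,\dots,\beta_n$ be independent Brownian motions. Consider the event that there exist $x_1,\dots,x_n\ge0$ with
\begin{equation}\label{slow}
x_1\le\delta n,\qquad\sum_{k<n}|x_{k+1}-x_k|\le\delta n,
\end{equation}
such that $x_k$ is quiet for $\beta_k$ for at least $n/2$ indices $k$. This event has probability at most $2^{-n}$.
\end{lem}

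\begin{proof}
Let $j\ge0$ be an integer. The set $[j\delta,(j+1)\delta)\cap[\sqrt\delta,\infty)$ lies in an interval $[x_0,(1+\sqrt\delta)x_0]$. By scaling, the probability that $[j\delta,(j+1)\delta)$ contains a quiet point is at most
\[
p(\delta):=\P\Big(\min_{1\le x\le1+\sqrt\delta}|\beta(x^2)|\le2\delta\Big)+\P\Big(\sup_{t\le\delta}|\beta(t)|\ge c_0/2\Big),
\]
and $p(\delta)\to0$ as $\delta\to0$. Under \eqref{slow}, the integers $j_k:=\lfloor x_k/\delta\rfloor$ satisfy $j_1+\sum|j_{k+1}-j_k|\le3n$. There are at most $2^n\binom{4n}n\le 32^n$ such sequences, and at most $2^n$ sets of indices. By independence, the event has probability at most $64^np(\delta)^{n/2}$. This is at most $2^{-n}$ for small $\delta$.
\end{proof}

We now fix $\delta$ such that Lemma \ref{quiet} holds and $16C_0\delta\le c_0$.

\begin{prop}\label{local}
Let $X$ be a continuous planar semimartingale and $r\ge2^{10}\e$. There is a random set $\cE$ with
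\begin{equation}\label{exc}
\E|\cE|\le C\Big(r^2+r\,\E\|V\|+\frac\e r\,\E\sup_{t\le T}|X_t-X_0|^2\Big)
\end{equation}
such that, almost surely, for all Borel sets $W$,
\begin{equation}\label{loc}
|(W\cap S_\e)\setminus\cE|\le C\,\frac{\mu(W+B_r)}{\log(r/\e)} .
\end{equation}
\end{prop}

\begin{proof}
Let $n:=\lfloor\log_2(r/\e)\rfloor-1$ and $r_k:=2^{-k}r$, so that $r_{n+1}\ge\e$. Let $\kappa\in(0,1)$ be a small constant, depending only on $\delta$ and $\varphi$.

\emph{Step 1: The exceptional set.} For $y\in\R^2$, set $\varphi_k(x):=\varphi((x-y)/r_k)$ and
\begin{equation}\label{Lk}
L^k_t:=\varphi_k(X_t)-\varphi_k(X_0)-\int_0^t\nabla\varphi_k(X)\cdot dV-\frac12\int_0^tD^2\varphi_k(X):d\la M\ra .
\end{equation}
This is jointly measurable in $(t,y,\omega)$. For fixed $y$, It\^o's formula gives $L^k=\int\nabla\varphi_k(X)\cdot dM$. The $\varphi_k$ have disjoint supports, so the $L^k$ are orthogonal. Moreover $\la L^k\ra_T=x_k^2$, where
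\[
x_k:=\big((\nabla\varphi\otimes\nabla\varphi)^{(r_k)}*A(y)\big)^{1/2}.
\]
Let $\cE_1$ be the set of $y$ for which \eqref{slow} holds and at least $n/2$ indices $k\le n$ satisfy
\begin{equation}\label{q}
\Big(x_k\ge\sqrt\delta\ \text{ and }\ |L^k_T|\le\delta x_k\Big)\quad\text{or}\quad
\Big(x_k<\sqrt\delta\ \text{ and }\ \sup_t|L^k_t|\ge c_0/2\Big).
\end{equation}
The $L^k$ vanish until the hitting time $\sigma$ of $\overline B(y,r/2)$, so $y\in\cE_1$ requires $\sigma\le T$. We apply Knight's theorem after time $\sigma$, under $\P(\cdot\,|\,\sigma\le T)$. Lemma \ref{quiet} then gives
\[
\P(y\in\cE_1)\le2^{-n}\P(\sigma\le T)\le\frac{4\e}r\,\P(y\in S_r).
\]
Let $\cE_2$ be the set of $y$ with $\sum_{k\le n}\int_0^T|\nabla\varphi_k(X)|\,|dV|>\kappa$. Integrating this sum in $y$ shows that $|\cE_2|\le Cr\|V\|/\kappa$. Since $|S_r|\le\pi(r+\sup_t|X_t-X_0|)^2$, the set $\cE:=\cE_1\cup\cE_2\cup B(X_0,r)$ satisfies \eqref{exc}.

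\emph{Step 2: Visited points have large fluctuations.} Let $A'$ and $\mu'$ be the restrictions of $A$ and $\mu$ to $W+B_r$. For $y\in W$, set $m_k:=G_{4r_k^2}*\mu'(y)$, $d_k:=(D^2\varphi)^{(r_k)}*A(y)$ and
\[
i_k:=\frac{(x_k^2-m_k)^2+(x_{k+1}^2-m_k)^2+d_k^2}{m_k}.
\]
For such $y$, the numbers $x_k$ and $d_k$ do not change if $A$ is replaced by $A'$. We apply Lemma \ref{fisher} to $A'$ and the three kernels $\nabla\varphi\otimes\nabla\varphi$, $(\nabla\varphi\otimes\nabla\varphi)^{(1/2)}$ and $D^2\varphi$, whose integrals are $I$, $I$ and $0$. Together with \eqref{weak}, it shows that
\begin{equation}\label{small}
\sum_{k\le n}i_k\le\kappa^2n,\qquad\cM\mu'(y)\le\kappa^2n
\end{equation}
for all $y\in W$ outside a set of area $C\|\mu'\|/(\kappa^2n)$. It remains to prove that no $y\in(W\cap S_\e)\setminus\cE$ satisfies \eqref{small}.

Assume that such a point $y$ does. We have $|x_k-\sqrt{m_k}|\le\sqrt{i_k}$ and $|x_{k+1}-\sqrt{m_k}|\le\sqrt{i_k}$. The Cauchy--Schwarz inequality gives $\sum_{k<n}|x_{k+1}-x_k|\le2\kappa n$. Also $x_1^2\le C\cM\mu'(y)\le C\kappa^2n$. Thus \eqref{slow} holds if $\kappa$ is small.

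At least $3n/4$ indices satisfy $i_k\le4\kappa^2$, and at most one satisfies $\varphi_k(X_T)\neq0$. So at least $n/2$ indices satisfy both $i_k\le4\kappa^2$ and $\varphi_k(X_T)=0$. Let $k$ be one of them, and notice that $\varphi_k(X_0)=0$. There are two cases.

$\bullet$ If $x_k\ge\sqrt\delta$, then \eqref{Lk} and $y\notin\cE_2$ give, for small $\kappa$,
\[
|L^k_T|\le\kappa+\tfrac12|d_k|\le\kappa+\kappa\sqrt{m_k}\le\kappa(x_k+3)\le\delta x_k .
\]

$\bullet$ If $x_k<\sqrt\delta$, then $m_k\le(\sqrt\delta+2\kappa)^2\le4\delta$ for small $\kappa$. The path goes from outside $B(y,r)$ to $B(y,\e)$, so $\varphi_k(X_t)=c_0$ at some time $t$. At that time $L^k_t\ge c_0-\kappa-C_0m_k\ge c_0/2$, provided $\kappa\le c_0/4$.

In both cases \eqref{q} holds. Hence $y\in\cE_1$, which is a contradiction.
\end{proof}

\begin{rem}
Let $T=1$ and let $X$ have coefficients with $\tr a\le K$ and $|b|\le K$. The choice $W=\R^2$, $r=\sqrt\e$ gives
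\begin{equation}\label{unif}
\ell\,\E|S_\e|\le C\,\E\int_0^1\tr a_t\,dt+C_K\,\ell\sqrt\e\qquad\text{for }\e\le2^{-20}.
\end{equation}
In particular, the range of $X$ has zero area almost surely.
\end{rem}

\subsection{General martingales}

\begin{thm}\label{universal}
There is an absolute constant $C$ such that \eqref{main2} holds for every right continuous $\R^2$-valued martingale $X$ on $[0,T]$ with $v:=\E|X_T-X_0|^2<\infty$.
\end{thm}

\begin{proof}
We may assume $X_0=0$. If $v\le2^{40}\e^2$, Doob's inequality gives $\E|S_\e|\le C\e^2$. Let $v>2^{40}\e^2$. If $X$ is continuous, we apply Proposition \ref{local} with $W=\R^2$ and $r=\e(v/\e^2)^{1/4}$. We have $\E\|\mu\|=v$ and $\E|\cE|\le Cv(\e^2/v)^{1/4}$, and the result follows.

In general, by right continuity, $S_\e$ is an increasing union of sets $S_\e(J)$ with $J=\{0=t_0<\dots<t_m=T\}$. It suffices to bound these. Let $\beta$ be a Brownian motion and $X'_0:=0$. For $i=1,\dots,m$, use the increment $\beta_i-\beta_{i-1}$ to sample $X_i'$ from the conditional law of $X_{t_i}$ given $(X_{t_0},\dots,X_{t_{i-1}})$, evaluated at $(X_0',\dots,X_{i-1}')$. Then $(X_i')$ has the law of $(X_{t_i})$, and it is a martingale in the filtration $(\cF^\beta_i)$. The Brownian martingale $\E[X_m'|\cF^\beta_t]$, $0\le t\le m$, is continuous, has total variance $v$, and passes through all the points $X_i'$. The continuous case therefore applies.
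\end{proof}

\begin{cor}
Let $(X_n)$ be a $\Z^2$-valued martingale, $R_n:=\#\{X_0,\dots,X_n\}$ and $v_n:=\E|X_n-X_0|^2<\infty$. Then
\[
\E R_n\le C\Big(1+\frac{v_n}{\log(2+v_n)}\Big).
\]
If $\E[|X_{n+1}-X_n|^2|\cF_n]\le\sigma^2$ for all $n$, then $\limsup_n R_n\log n/n\le C\sigma^2$ almost surely.
\end{cor}

\begin{proof}
The discs of radius $1/2$ centred at lattice points are disjoint, so the first claim is Theorem \ref{universal} with $\e=1/2$. For the second, cover the first $n$ steps by $\lceil n/m\rceil$ blocks of $m:=\lceil\sqrt n\rceil$ steps. The number of sites visited in a block is at most $m+1$. Given the past, its mean is at most $C(1+\sigma^2m/\log(2+\sigma^2m))$. By Azuma's inequality, $R_n$ exceeds the sum of these bounds by $n^{9/10}$ with probability at most $\exp(-n^{3/10}/C)$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{rem}
By \cite{DE}, the simple random walk attains both bounds up to the value of $C$. We do not identify the best constant.
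\end{rem}

\section{Stability}

In this section and in Appendix B, $T=1$, constants may depend on $K$, and we work under the following assumption.

\begin{assum}\label{ass}
$X_0=0$, and for some $K\ge2$ and $\eta\in(0,1]$, the process $X$ has coefficients satisfying
\[
\tr a\le K,\qquad|b|\le\eta,\qquad\E\int_0^1|a_t-I|\,dt\le\eta .
\]
\end{assum}

Notice that $a$ is allowed to degenerate. We set
\[
\nu:=\int_0^1\delta_{X_t}\,dt,\qquad f_s:=G_s*\nu .
\]
The next lemma is a spatially averaged form of the exponential law of Kallianpur and Robbins \cite{KR}. Its proof is the subject of Appendix B.

\begin{lem}\label{laplace}
Under Assumption \ref{ass}, for $\theta\in(0,1]$, $N\ge2$ and $s=e^{-N}$,
\[
\Big|N\,\E\int_{\R^2}\Big(1-\exp\Big(-\frac{2\pi f_s(z)}{\theta N}\Big)\Big)dz-\frac{2\pi}{1+\theta}\Big|
\le\frac C{\theta^2}\big(\sqrt\eta+N^{-1/4}\log N\big).
\]
\end{lem}

\begin{thm}\label{stability}
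For all $K\ge2$ and $\alpha>0$, there exist $\eta,\e_0>0$ such that $\big|\ell\,\E|S_\e|-\pi\big|\le\alpha$ for all $\e\le\e_0$ and all $X$ satisfying Assumption \ref{ass}.
\end{thm}

\begin{proof}
Fix $\theta\in(0,1/16)$. The terms $o(1)$ below tend to $0$ with $\e$, uniformly in $X$.

\emph{Step 1: Lower bound.} Take $N=(2+\theta)\ell$, so that $s=\e^{2+\theta}$. The integral of $f_s$ outside $S_\e$ is at most $\exp(-\e^{-\theta}/2)$. We bound the integrand of Lemma \ref{laplace} by $1$ on $S_\e$ and by $2\pi f_s/(\theta N)$ elsewhere. This gives
\[
\ell\,\E|S_\e|\ge\frac{2\pi}{(1+\theta)(2+\theta)}-\frac{C\sqrt\eta}{\theta^2}-o(1).
\]

\emph{Step 2: Upper bound.} Take $\gamma=\theta^{1/4}$, $r=\e^{1-\gamma}$, $s=r^2$ and $N=2(1-\gamma)\ell$. Let $W:=\{f_s\le\sqrt\theta N\}$. By Lemma \ref{laplace},
\[
\ell\,\E|W^c|\le\frac{\pi}{(1-\gamma)(1-e^{-2\pi/\sqrt\theta})}+\frac{C\sqrt\eta}{\theta^2}+o(1).
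\]
Let $(y_j)$ be a maximal $r$-separated subset of $W\cap S_r$. The discs $B(y_j,2r)$ cover the part of the path which lies in $W+B_r$. Each of them has $\mu$-measure at most $Cr^2f_s(y_j)\le C\sqrt\theta Nr^2$, because $\mu\le K\nu$. The discs $B(y_j,r/2)$ are disjoint and contained in $S_{2r}$. Hence, by \eqref{unif}, for small $\e$,
\[
\E\,\mu(W+B_r)\le C\sqrt\theta\,N\,\E|S_{2r}|\le C\sqrt\theta .
\]
Since \eqref{loc} holds for all Borel sets simultaneously, it applies to the random set $W$. As $\E|\cE|\le C(r+\e^\gamma)$, we obtain
\[
\ell\,\E|W\cap S_\e|\le C\sqrt\theta/\gamma+o(1)=C\theta^{1/4}+o(1).
\]
We conclude by choosing first $\theta$, then $\eta$, and finally $\e_0$.
\end{proof}

\section{The limit theorem}

\begin{thm}\label{limit}
For every continuous $\R^2$-valued semimartingale on $[0,T]$,
\[
\log(1/\e)\,|S_\e|\longrightarrow\pi\cD_T\qquad\text{in probability, as }\e\to0 .
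\]
\end{thm}

\begin{proof}
\emph{Step 1: Reduction.} The range and $\cD_T$ are invariant under continuous time changes. We stop $X$ at $T$ and use the clock $t+\tr\la M\ra_t+\int_0^t|dV|$. We then restrict the new process to a deterministic horizon, which contains the whole path with probability close to $1$. We may therefore assume that $X$ has coefficients with $\tr a+|b|\le1$. In this case we prove convergence in $L^1$. Constants in Steps 4 and 5 may depend on $T$.

Let $h=T/m\le1$, $t_i:=ih$, $J_i:=[t_i,t_{i+1}]$ and $\E_i:=\E[\,\cdot\,|\cF_{t_i}]$. Let $\bar a_i$ be the average of $a$ over $J_{i-1}$, with $\bar a_0:=0$, and set
\[
\eta_i:=\frac1h\,\E_i\int_{J_i}|a_t-\bar a_i|\,dt,\qquad\xi_i:=\ell\,|S_\e(J_i)| .
\]
By the continuity of translations in $L^1$ and dominated convergence, as $h\to0$,
\begin{equation}\label{freeze}
h\sum_i\E\eta_i\to0,\qquad h\sum_i\sqrt{\det\bar a_i}\to\cD_T\ \text{ in }L^1 .
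\end{equation}

\emph{Step 2: Conditional means.} Fix $\gamma\in(0,1/2)$. Let $\Sigma$ be an $\cF_{t_i}$-measurable symmetric matrix with eigenvalues in $[\gamma,2]$. The process
\[
\tilde X_u:=h^{-1/2}\Sigma^{-1}(X_{t_i+hu}-X_{t_i}),\qquad u\in[0,1],
\]
has covariance $\tilde a=\Sigma^{-1}a\Sigma^{-1}$, with $\tr\tilde a\le\gamma^{-2}$, and a drift bounded by $\sqrt h/\gamma$. Its sausages satisfy
\[
h\det\Sigma\;|\tilde S_{\e/(2\sqrt h)}|\le|S_\e(J_i)|\le h\det\Sigma\;|\tilde S_{\e/(\gamma\sqrt h)}| .
\]
The bound \eqref{unif} and Theorem \ref{stability} are uniform in the process, and they apply under $\P(\cdot|E)$ for $E\in\cF_{t_i}$. So they also hold for $\E_i$.

We claim that the following three statements hold if $\eta\le\gamma^3$ and $h$ are small in terms of $\gamma$, and $\e$ is small in terms of $\gamma$ and $h$.

\medskip
(i) $\E_i\xi_i\le Ch$. This is \eqref{unif} with $\Sigma=I$.

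\medskip
(ii) On $E_i:=\{\eta_i\le\eta,\ \bar a_i\ge\gamma^2I\}$, we have $|\E_i\xi_i-\pi h\sqrt{\det\bar a_i}|\le\gamma h$. Indeed, $\Sigma=\bar a_i^{1/2}$ gives $\E_i\int_0^1|\tilde a-I|\le\eta/\gamma^2$, and Theorem \ref{stability} applies with $K=\gamma^{-2}$ and $\alpha=\gamma/2$.

\medskip
(iii) On $\{\eta_i\le\eta\}\setminus E_i$, we have $\sqrt{\det\bar a_i}\le\gamma$ and $\E_i\xi_i\le C\gamma h$. Indeed, $\Sigma=(\bar a_i+\gamma^2I)^{1/2}$ gives $\det\Sigma\le2\gamma$ and $\E_i\int_0^1\tr\tilde a\le3$, and \eqref{unif} applies.

\medskip
\emph{Step 3: Second moments.} The process $\xi(t):=\ell|S_\e([t_i,t])|$, $t\in J_i$, is adapted and increasing. It is continuous, because positive level sets of a distance function have zero area. We have $\xi_i-\xi(t)\le\ell|S_\e([t,t_{i+1}])|$, so the argument for (i) gives $\E[\xi_i-\xi(t)|\cF_t]\le Ch$. Using Riemann sums and Fatou's lemma, we deduce
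\[
\E(\xi_i-\xi(t_i))^2=2\,\E\int_{J_i}(\xi_i-\xi(t))\,d\xi(t)\le Ch^2 .
\]
Since $\xi(t_i)=\pi\e^2\ell$, we get $\E\xi_i^2\le Ch^2$ for small $\e$.

\emph{Step 4: Overlaps.} We have
\[
\sum_i\xi_i-\ell|S_\e|=\sum_{i\ge1}\zeta_i,\qquad\text{where }\ \zeta_i:=\ell\,|S_\e(J_i)\cap S_\e([0,t_i])|\le\xi_i .
\]
The compact set $R_i:=X([0,t_i])$ has zero area. We can cover it by an open set of arbitrarily small area, chosen in an $\cF_{t_i}$-measurable way among the finite unions of rational squares. Applying \eqref{krylov} after time $t_i$, conditionally on this choice, we find that $\det a_t=0$ for almost every $t\in J_i$ with $X_t\in R_i$. On $E_i$, such times satisfy $|a_t-\bar a_i|\ge\gamma^2$.

We now apply Proposition \ref{local} on $J_i$, with $r=\sqrt\e$ and $W=S_\e([0,t_i])$. The sets $W+B_r$ decrease to $R_i$, so
\[
\limsup_{\e\to0}\E[\zeta_i\1_{E_i}]\le C\,\E\Big[\1_{E_i}\int_{J_i}\1_{R_i}(X_t)\,dt\Big]\le\frac{Ch\eta}{\gamma^2}\le C\gamma h .
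\]
Outside $E_i$, we use $\zeta_i\le\xi_i$ together with (i) and (iii).

\emph{Step 5: Conclusion.} The variables $\xi_i-\E_i\xi_i$ are orthogonal, so by Step 3 their sum has $L^2$ norm at most $C\sqrt h$. Steps 2 and 4 then give
\[
\limsup_{\e\to0}\E\Big|\ell|S_\e|-\pi h\sum_i\sqrt{\det\bar a_i}\Big|\le C\Big(\gamma+\sqrt h+h\sum_i\P(\eta_i>\eta)\Big).
\]
We let $h\to0$, using \eqref{freeze}, and then $\gamma\to0$.
\end{proof}

\begin{cor}
For every continuous function $g$ on $\R^2$,
\[
\log(1/\e)\int_{S_\e}g(y)\,dy\longrightarrow\pi\int_0^Tg(X_t)\,d\cD_t\qquad\text{in probability.}
\]
Thus the range, as a set, determines the image of the measure $d\cD$ under $X$.
\end{cor}

\begin{proof}
Apply Theorem \ref{limit} on $[0,t_j]$ for each point $t_j$ of a partition. The set $S_\e([0,t_{j+1}])\setminus S_\e([0,t_j])$ lies within distance $\e$ of $X([t_j,t_{j+1}])$. It remains to let the mesh of the partition tend to $0$.
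\end{proof}

\appendix
\section{Appendix A}

We prove Lemma \ref{fisher}. We first reduce to the scalar case. Choose unit vectors $e_1,e_2,e_3$ such that the $e_i\otimes e_i$ form a basis of the symmetric matrices. Write $\chi=\sum\chi_i\,e_i\otimes e_i$ and $\nu_i:=Ae_i\cdot e_i$. Then $0\le\nu_i\le\mu$ and
\[
\chi^{(r_k)}*A-c_\chi m_k=\sum_{i=1}^3\Big(\chi_i^{(r_k)}*\nu_i-\Big(\int\chi_i\Big)G_{4r_k^2}*\nu_i\Big).
\]
So it suffices to treat a scalar kernel $\chi$ with integral $c_\chi$, and a finite positive measure $\nu\ne0$ in place of both $A$ and $\mu$. Set $f_s:=G_s*\nu$ and
\[
e_s:=\frac{|\nabla f_s|^2}{f_s(1+f_s/\lambda)^2},\qquad U_\beta:=\int_0^\infty G_{\beta s}*e_s\,ds\quad\text{for }\beta\ge1 .
\]
Constants may depend on $\chi$.

\medskip
\emph{Step 1: We show that $\|U_\beta\|_{L^2}^2\le C\lambda\|\nu\|$, uniformly in $\beta\ge1$.} For $R>0$,
\[
\Big(\partial_s-\frac12\Delta\Big)\frac{Rf_s}{R+f_s}=\frac{R^2|\nabla f_s|^2}{(R+f_s)^3}=:e^R_s .
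\]
Duhamel's formula on $[s_0,S]$, with $s_0\downarrow0$, gives
\begin{equation}\label{duh}
\int_0^SG_{S-s}*e_s^R\,ds\le\min(R,f_S),\qquad\text{and hence}\qquad\int_0^\infty\!\!\int e_s^R\,dx\,ds\le\|\nu\| .
\end{equation}
For $s'\le s$, we have $G_{\beta(s+s')}\le3G_{3\beta s-s'}$. Using \eqref{duh} with $S=3\beta s$, we get
\[
\Big\|\int_0^\infty G_{\beta s}*e^R_s\,ds\Big\|_{L^2}^2
=2\int_0^\infty\!\!\int e^R_s\Big(\int_0^sG_{\beta(s+s')}*e^R_{s'}\,ds'\Big)dx\,ds\le6R\|\nu\| .
\]
A direct integration shows that $e_s=2\int_0^\lambda e_s^R\,dR/R$. The claim follows by Minkowski's inequality.

\medskip
\emph{Step 2: We show that if $\cM\nu(y)\le\lambda$, then for all $\rho>0$,}
\begin{equation}\label{pt}
\frac{\big(\chi^{(\rho)}*\nu(y)-c_\chi f_{4\rho^2}(y)\big)^2}{f_{4\rho^2}(y)}\le C\int_0^{\rho^2}\frac{s^2}{\rho^4}\,G_{8\rho^2}*e_s(y)\,ds .
\end{equation}
By translation and scaling, we may take $y=0$ and $\rho=1$. The function $u(s):=\chi*f_s(0)$ is smooth on $[0,\infty)$, with $u^{(j)}(s)=2^{-j}(\Delta^j\chi)*f_s(0)$. For $\sigma\in[1/2,1]$, Taylor's formula gives
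\[
\chi*\nu(0)-c_\chi f_4(0)=(\chi-c_\chi G_{4-\sigma})*f_\sigma(0)-\sigma u'(\sigma)+\frac{\sigma^2}2u''(\sigma)-\frac12\int_0^\sigma s^2u'''(s)\,ds .
\]
For $j\ge1$, $\Delta^j\chi$ is the divergence of a smooth compactly supported field. The function $\chi-c_\chi G_{4-\sigma}$ is the divergence of a field bounded by $CG_{4-\sigma}$. To see this, take a radial $\chi_0\in C_c^\infty(B_1)$ with integral $c_\chi$. Then $\chi-\chi_0$ is the divergence of a smooth compactly supported field, and $\chi_0-c_\chi G_{4-\sigma}$ is the divergence of
\[
-\frac{x}{2\pi|x|^2}\int_{|z|>|x|}(\chi_0-c_\chi G_{4-\sigma})\,dz .
\]
We integrate by parts and average over $\sigma$ to obtain
\[
|\chi*\nu(0)-c_\chi f_4(0)|\le C\int_0^1s^2\int G_{4-s}\,|\nabla f_s|\,dz\,ds .
\]
Since $\nu(B(z,t))\le\lambda(t+|z|)^2$, we have $f_s(z)\le C\lambda(1+|z|^2/s)$. Therefore $|\nabla f_s|\le Cs^{-1}(1+|z|^2)\sqrt{f_se_s}$ for $s\le1$. By the Cauchy--Schwarz inequality, the square of the last integral is at most
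\[
C\Big(\int_0^1\!\!\int G_{4-s}f_s\,dz\,ds\Big)\Big(\int_0^1s^2\!\int(1+|z|^2)^2G_{4-s}\,e_s\,dz\,ds\Big).
\]
The first factor equals $f_4(0)$, and $(1+|z|^2)^2G_{4-s}\le CG_8$. This proves \eqref{pt}.

\medskip
\emph{Step 3: Conclusion.} Take $\rho=r_k$ in \eqref{pt}, and split the integral over the intervals $(4^{-j-1}r_k^2,4^{-j}r_k^2]$, $j\ge0$. On the $j$-th interval, $G_{8r_k^2}\le4G_{\beta_js}$ with $\beta_j:=32\cdot4^j$. For fixed $j$, these intervals are disjoint as $k$ varies. So on $\{\cM\nu\le\lambda\}$, the sum in Lemma \ref{fisher} is at most $U:=C\sum_j16^{-j}U_{\beta_j}$. By Step 1, $\|U\|_{L^2}^2\le C\lambda\|\nu\|$. Chebyshev's inequality and \eqref{weak} give
\[
|\{U>\lambda\}|+|\{\cM\nu>\lambda\}|\le C\|\nu\|/\lambda,
\]
which proves the lemma. \qed

\section{Appendix B}

We prove Lemma \ref{laplace}. Let $\beta$ be a planar Brownian motion, independent of the filtration of $X$. For $y\in\R^2$, set $Y_s:=y+\beta_{1-s}$, $0\le s\le1$. Let $\Q:=dy\otimes\P$. Under $\Q$, given $X$, each $Y_s$ is distributed according to the Lebesgue measure.

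For $k\in[0,N]$, set $F_k:=f_s(Y_s)$ with $s=e^{-k}$. Given $y$ and the whole path of $X$, the process $F$ is a bounded continuous martingale in $k$, with
\[
\la F\ra_k=\int_{e^{-k}}^1|\nabla f_s(Y_s)|^2ds .
\]
We want to show that $F$ nearly has the bracket of a Feller diffusion. Define
\[
\Delta_k:=\la F\ra_k-\frac1\pi\int_0^kF_j\,dj,\qquad\Delta^*:=\sup_{k\le N}|\Delta_k|,\qquad
\cN(\zeta):=\int_{\{|y|\le N^{1/4}\}}\min(\zeta,N^2)\,d\Q .
\]
The functional $\cN$ is subadditive on nonnegative variables, and
\begin{equation}\label{tail}
\Q(\zeta>x)\le c/x\ \text{ for all }x>0\qquad\Longrightarrow\qquad\cN(\zeta)\le\pi\sqrt N+2c\log N .
\end{equation}
In Steps 1 to 5 we prove that
\begin{equation}\label{goal}
\cN(\Delta^*)\le C\big(\sqrt\eta\,N+N^{3/4}\log N\big).
\end{equation}

We use the kernels
\[
H_s(x):=\frac{x}{\pi|x|^2}\big(1-e^{-|x|^2/2s}\big),\qquad\Gamma_s:=DH_s .
\]
The field $H_s$ is a gradient with divergence $2G_s$. Thus $\Gamma_s$ is symmetric, solves the heat equation, and has Fourier transform $2|\xi|^{-2}\xi\otimes\xi\,e^{-s|\xi|^2/2}$. Moreover,
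\begin{equation}\label{ker}
\frac12\Delta H_s=\nabla G_s,\qquad|\Gamma_s(x)|\le\frac C{s+|x|^2},\qquad\int|\Gamma_s|^2dx=\frac1{\pi s}.
\end{equation}
Define
\begin{gather*}
Z_s^t(z):=\int_0^t\Gamma_s(z-X)\,dM,\qquad u_s(z):=\frac12\int_0^1(a_t-I):\Gamma_s(z-X_t)\,dt,\\
w_s(z):=H_s(z-X_1)-H_s(z)+\int_0^1\Gamma_s(z-X_t)b_t\,dt .
\end{gather*}
It\^o's formula for $H_s(z-X_t)$ provides a jointly continuous version of $Z$, and shows that
\begin{equation}\label{dec}
\nabla f_s=Z_s^1-\nabla u_s+w_s .
\end{equation}

\medskip
\emph{Step 1: Maximal inequalities.} Let $p_s(x):=s^{1/3}(s+|x|^2)^{-4/3}$, and set
\[
\rho^*:=\sup_{0<s\le1}p_s*\nu(Y_s),\qquad u^*:=\sup_{0<s\le1}|u_s(Y_s)| .
\]
We claim that
\begin{equation}\label{max}
\Q(\rho^*>x)\le C/x,\qquad\Q(u^*>x)\le C\eta/x .
\end{equation}
Let $|z-z'|\le\sqrt s$. Then $p_s*\nu(z)\le C\cM\nu(z')$. With $\Gamma(x):=D(x/(\pi|x|^2))$, we also have
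\[
\big|\Gamma_s(z-x)-\Gamma(z'-x)\1_{\{|z'-x|>2\sqrt s\}}\big|\le C\sqrt s\,(\sqrt s+|z'-x|)^{-3}.
\]
So $|u_s(z)|$ is bounded by a multiple of the first two functions in \eqref{weak}, evaluated at $z'$ and applied to the entries of $\int_0^1(a_t-I)\delta_{X_t}dt$. This measure has mean total variation at most $\eta$.

We now argue as in \cite{BGS}. Given $X$, let $s$ decrease from $1$, and stop when the quantity under consideration first reaches $x$. By the strong Markov property, $|Y_0-Y_s|\le\sqrt s$ with conditional probability $1-e^{-1/2}$. In that case the corresponding maximal function is at least $x/C$ at $Y_0$. Since $Y_0$ is Lebesgue distributed, \eqref{weak} gives \eqref{max}.

\medskip
\emph{Step 2: Removal of $u$ and $w$.} Set
\[
\Lambda_k:=\int_{e^{-k}}^1|Z^1_s(Y_s)|^2ds,\qquad z_s:=\sup_{t\le1}|Z_s^t(Y_s)|,\qquad\Lambda^*:=\int_{e^{-N}}^1z_s^2\,ds .
\]
By Doob's inequality and \eqref{ker}, $\int\Lambda^*d\Q\le CN$.

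Plancherel's identity gives $\|H_s(\cdot-x)-H_s\|_{L^2}^2\le C|x|/\sqrt s$. By Minkowski's inequality, the last term of $w_s$ has squared $L^2$ norm at most $\eta^2/(\pi s)$. Thus $\int_{e^{-N}}^1|w_s(Y_s)|^2ds$ has $\Q$-integral at most $C(1+\eta N)$.

Given $X$ and $y$, the process $u_s(Y_s)$ is a continuous martingale in $k$, with total bracket $\int_{e^{-N}}^1|\nabla u_s(Y_s)|^2ds$. We stop it when its modulus first is at least $N$. With \eqref{max}, this gives
\[
\cN\Big(\int_{e^{-N}}^1|\nabla u_s(Y_s)|^2ds\Big)\le2\int\min(u^*,N)^2\,d\Q\le C\eta N .
\]
Hence $\zeta:=\int_{e^{-N}}^1|w_s-\nabla u_s|^2(Y_s)\,ds$ satisfies $\cN(\zeta)\le C(1+\eta N)$. By \eqref{dec}, $|\la F\ra_k-\Lambda_k|\le\zeta+2\sqrt{\zeta\Lambda^*}$. We apply the Cauchy--Schwarz inequality on $\{\zeta\le N^2\}$ and obtain
\begin{equation}\label{e1}
\cN\Big(\sup_k|\la F\ra_k-\Lambda_k|\Big)\le\cN(\zeta)+C\sqrt{N\cN(\zeta)}\le C\big(\sqrt\eta\,N+\sqrt N\big).
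\end{equation}

\medskip
\emph{Step 3: A law of large numbers over the scales.} We now fix $k$, condition on $Y$, and work with the time $t$ of the process $X$. Set
\[
\Lambda'_k:=\int_{e^{-k}}^1\int_0^1a_t:\Gamma_s(Y_s-X_t)^2\,dt\,ds .
\]
By It\^o's formula and the stochastic Fubini theorem,
\[
\Lambda_k-\Lambda_k'=2\int_0^1\Big(\int_{e^{-k}}^1\Gamma_s(Y_s-X_t)Z_s^t(Y_s)\,ds\Big)\cdot dM_t .
\]
From \eqref{ker}, we have $\int|\Gamma_s(Y_s-x)|^q\nu(dx)\le C\rho^*s^{1-q}$ for $q=4$ and $q=4/3$. For $s'\le s$, H\"older's inequality gives
\[
\int|\Gamma_s(Y_s-x)|\,|\Gamma_{s'}(Y_{s'}-x)|\,\nu(dx)\le\frac{C\rho^*}{\sqrt{ss'}}\Big(\frac{s'}s\Big)^{1/4}.
\]
So the bracket of the stochastic integral is at most
\[
C\rho^*\iint_{e^{-N}\le s'\le s\le1}(\sqrt s\,z_s)(\sqrt{s'}\,z_{s'})\Big(\frac{s'}s\Big)^{1/4}\frac{ds}s\frac{ds'}{s'}\le C\rho^*\Lambda^* .
\]
A continuous local martingale $L$, null at $0$, satisfies $\P(|L_1|>x)\le2\E\min(\la L\ra_1/x^2,1)$. Distinguishing whether or not $\rho^*>x/\sqrt N$, we get
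\[
\Q(|\Lambda_k-\Lambda_k'|>x)\le2\,\Q\Big(\rho^*>\frac x{\sqrt N}\Big)+\frac C{x\sqrt N}\int\Lambda^*d\Q\le\frac{C\sqrt N}x .
\]
By \eqref{tail}, for each $k\le N$,
\begin{equation}\label{e2}
\cN(|\Lambda_k-\Lambda'_k|)\le C\sqrt N\log N .
\end{equation}

\medskip
\emph{Step 4: Identification of the compensator.} Let $\psi_s:=s|\Gamma_s|^2-G_s/\pi$. Then $\psi_s=\psi_1^{(\sqrt s)}$, $\int\psi_1=0$ and $|\psi_s|\le Cp_s$. For all $k\le N$,
\[
\Big|\Lambda'_k-\frac1\pi\int_0^kF_j\,dj\Big|\le\int_{e^{-N}}^1\int_0^1|a_t-I|\,|\Gamma_s(Y_s-X_t)|^2dt\,ds+\int_{e^{-N}}^1|\psi_s*\nu(Y_s)|\frac{ds}s .
\]
The first term has $\Q$-integral at most $\eta N$. We split the contribution of the second term to $\cN$ into three parts.

$\bullet$ The set $\{\rho^*>N^2\}$ contributes at most $C$, by \eqref{max}.

$\bullet$ The values $|\psi_s*\nu(Y_s)|\le1/N$ contribute at most $\pi\sqrt N$.

$\bullet$ The remaining values lie in $(1/N,CN^2]$. Set $g(z)^2:=\int_0^\infty|\psi_s*\nu(z)|^2ds/s$. Since each $Y_s$ is Lebesgue distributed, these values contribute at most
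\[
\E\int\min\big(Ng^2,\sqrt N\,g,CN^3\big)\,dz\le C\sqrt N\log N .
\]
Here we used $|\{g>x\}|\le C/x$, which follows from \eqref{weak}.

Altogether,
\begin{equation}\label{e3}
\cN\Big(\sup_k\Big|\Lambda'_k-\frac1\pi\int_0^kF_j\,dj\Big|\Big)\le C\big(\eta N+\sqrt N\log N\big).
\end{equation}

\medskip
\emph{Step 5: Proof of \eqref{goal}.} Divide $[0,N]$ into $\lceil N^{1/4}\rceil$ equal intervals with endpoints $k_i$. Since $\la F\ra$ is increasing and $0\le F\le C\rho^*$,
\[
\Delta^*\le\max_i|\Delta_{k_i}|+CN^{3/4}\rho^* .
\]
For the maximum, we use \eqref{e1} and \eqref{e3} once, and \eqref{e2} for each $k_i$. For the last term, we use \eqref{max} and \eqref{tail}. This proves \eqref{goal}.

\medskip
\emph{Step 6: Conclusion.} Let
\[
\lambda_k:=\frac{2\pi}{(1+\theta)N-k},\qquad\Theta_k:=\frac12\int_0^k\lambda_j^2\,d\Delta_j .
\]
We have $d\lambda_k/dk=\lambda_k^2/(2\pi)$. So, given $X$ and $y$, the process $\exp(-\lambda_kF_k-\Theta_k)$ is a multiple of the stochastic exponential of $-\int\lambda\,dF$. An integration by parts gives $|\Theta|\le\lambda_N^2\Delta^*$. If we stop this local martingale when $|\Theta|$ reaches $1$, it is bounded. Therefore, for each $y$,
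\[
\big|\E e^{-\lambda_NF_N}-\E e^{-\lambda_0F_0}\big|\le C\,\E\min(\lambda_N^2\Delta^*,1)\le C\lambda_N^2\,\E\min(\Delta^*,N^2).
\]
We use this bound for $|y|\le N^{1/4}$. For the other $y$, the left side is at most $\lambda_N\E f_1(y)$, whose integral over $\{|y|>N^{1/4}\}$ is at most $C\lambda_N/\sqrt N$ by Chebyshev's inequality. Finally, $\int(1-e^{-\lambda_0f_1})\,dy=\lambda_0+O(\lambda_0^2)$, because $f_1$ is a probability density bounded by $1$. With $s=e^{-N}$, we obtain
\[
\Big|\E\int\big(1-e^{-\lambda_Nf_s(z)}\big)dz-\lambda_0\Big|\le C\Big(\lambda_N^2\,\cN(\Delta^*)+\frac{\lambda_N}{\sqrt N}+\lambda_0^2\Big).
\]
We multiply by $N$ and use \eqref{goal}. This proves Lemma \ref{laplace}. \qed

\begin{thebibliography}{99}
\bibitem{AHR} O. Angel, M. Holmes and A. Ram\'\i rez, Balanced excited random walk in two dimensions, \emph{Ann. Probab.} 51 (2023).
\bibitem{BM} R. Ba\~nuelos and P. J. M\'endez-Hern\'andez, Space-time Brownian motion and the Beurling--Ahlfors transform, \emph{Indiana Univ. Math. J.} 52 (2003).
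\bibitem{BCP} A. Benedek, A. P. Calder\'on and R. Panzone, Convolution operators on Banach space valued functions, \emph{Proc. Nat. Acad. Sci. USA} 48 (1962).
\bibitem{BKS} I. Benjamini, G. Kozma and B. Schapira, A balanced excited random walk, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011).
\bibitem{BGS} D. L. Burkholder, R. F. Gundy and M. L. Silverstein, A maximal function characterization of the class $H^p$, \emph{Trans. Amer. Math. Soc.} 157 (1971).
\bibitem{CF} I. Chavel and E. A. Feldman, The Lenz shift and Wiener sausage in Riemannian manifolds, \emph{Compositio Math.} 60 (1986).
\bibitem{DE} A. Dvoretzky and P. Erd\H os, Some problems on random walk in space, \emph{Proc. Second Berkeley Symp. Math. Statist. Probab.} (1951).
\bibitem{GS} D. Gilbarg and J. Serrin, On isolated singularities of solutions of second order elliptic differential equations, \emph{J. Analyse Math.} 4 (1955/56).
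\bibitem{KR} G. Kallianpur and H. Robbins, Ergodic property of the Brownian motion process, \emph{Proc. Nat. Acad. Sci. USA} 39 (1953).
\bibitem{K} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.
\bibitem{LG} J.-F. Le Gall, Sur la saucisse de Wiener et les points multiples du mouvement brownien, \emph{Ann. Probab.} 14 (1986).
\bibitem{Q} S. Qin, Recurrence and range of the balanced excited random walk $M(2,1,2)$, arXiv:2609.30045 (2026).
\bibitem{R} D. Ray, Sojourn times and the exact Hausdorff measure of the sample path for planar Brownian motion, \emph{Trans. Amer. Math. Soc.} 106 (1963).
\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, third edition, Springer, 1999.
\bibitem{Sp} F. Spitzer, Electrostatic capacity, heat flow, and Brownian motion, \emph{Z. Wahrsch. Verw. Gebiete} 3 (1964).
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
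\bibitem{Sz} A.-S. Sznitman, Some bounds and limiting results for the measure of Wiener sausage of small radius associated with elliptic diffusions, \emph{Stochastic Process. Appl.} 25 (1987).
\end{thebibliography}

\end{document}
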